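\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{The number of genus 2 curves over $\Q$ whose Jacobian has a rational 3-torsion point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of integral binary sextic forms $f$ of height at most $X$, for which the Jacobian of $y^2=f$ has a rational point of order $3$, is $cX^3\log X+O(X^3)$. The constant $c$ is an explicit product of real and $p$-adic volumes. We also give an asymptotic formula for genus $2$ curves with a marked rational Weierstrass point. These results extend the Harron--Snowden count of elliptic curves with a rational $3$-torsion point to abelian surfaces. The main step is to bound the number of forms $f=G^2+\lambda H^3$ in which the two summands nearly cancel.
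\end{abstract}

\section{Introduction}

\subsection{Main results}

For a real binary form $U$, let $\|U\|$ be the largest absolute value of its coefficients. A squarefree binary sextic form $f\in\Z[x,z]$ defines a genus $2$ curve $y^2=f(x,z)$, with Jacobian $J_f$. In this paper we count the forms for which $J_f$ has a rational point of order $3$. Put
\[
N(X)=\#\{f\in \Z[x,z] \text{ a squarefree sextic form}:\ \|f\|\le X,\ J_f(\Q)[3]\neq 0\}.
\]
Let $\sigma_\infty$ be the volume of the set
\[
\{(G,\lambda,H)\in\R^4\times\R\times\R^3:\ \|G^2+\lambda H^3\|\le 1,\ 1\le\|H\|<2\},
\]
where $G$ is a binary cubic form and $H$ is a binary quadratic form. This set is unbounded, but we will see that its volume is finite.

\begin{theorem}\label{thm:main}
For $X\ge2$ we have $N(X)=cX^3\log X+O(X^3)$, where
\[
c=\frac{\sigma_\infty}{12\log 2}\cdot\frac{55}{56}\cdot\prod_{p\ge3}\left(1-\frac{p+2}{p^3(p^2+p+1)}\right).
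\]
All but $O(X^{3-1/3000})$ of the forms counted by $N(X)$ satisfy $J_f(\Q)[3]\cong\Z/3\Z$.
\end{theorem}

Theorem \ref{thm:main} counts equations. Our second result counts isomorphism classes. A genus $2$ curve over $\Q$ with a marked rational Weierstrass point has a unique model
\[
y^2=x^5+c_2x^3+c_3x^2+c_4x+c_5,\qquad c_k\in\Z,
\]
such that no prime $p$ satisfies $p^{2k}\mid c_k$ for all $k$. Following Bhargava and Gross \cite{BG}, its height is $\max_k|c_k|^{20/k}$. The number of such curves of height at most $X$ has order of magnitude $X^{7/10}$.

\begin{theorem}\label{thm:odd}
There is a constant $c'>0$ such that the number of genus $2$ curves over $\Q$ with a marked rational Weierstrass point and height at most $X$, whose Jacobian has a rational point of order $3$, is asymptotic to $c'X^{1/4}$.
\end{theorem}

A formula for $c'$ is given in \eqref{eq:cprime}.

\paragraph{Motivation.} Most Jacobians in these families have no rational torsion, and one would like to know how often a given torsion point occurs. For elliptic curves over $\Q$ this is understood. In dimension two, as far as we know, not even the order of magnitude was known for any odd prime. We settle the case of the prime $3$. We do not treat larger primes or higher genus.

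\subsection{Previous work on related topics}

\paragraph{Elliptic curves.} Harron and Snowden \cite{HS} found the order of growth of the number of elliptic curves over $\Q$ with each possible torsion group, and an asymptotic formula for $\Z/3\Z$. Their work was refined and extended to other level structures and other fields in \cite{CKV,PPV,BN}. Gajovi\'c, Radi\v{c}evi\'c and Verzobio \cite{GRV} computed the local densities of $3$-torsion by $p$-adic integration on explicit modular parametrizations. We compute our local factors by the same kind of change of variables.

\paragraph{Higher genus.} Here the general results come from Hilbert's irreducibility theorem. The large sieve bound of Cohen \cite{Cohen} gives $N(X)\ll X^{13/2}\log X$. The stabilizer of a non-zero vector has index $80$ in $\operatorname{GSp}_4(\F_3)$, so the theorem of Castillo and Dietmann \cite{CD} improves this to $N(X)\ll X^{6+1/80+\ve}$. Theorem \ref{thm:main} shows that the true exponent is $3$.

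\paragraph{Level-3 structures in genus 2.} The link between points of order $3$ and ways of writing a sextic as a square plus a cube goes back to Clebsch. We use the version of Bruin, Flynn and Testa \cite{BFT}. For curves with a marked Weierstrass point, full level-$3$ structures are governed by a complex reflection group; see Calegari, Chidambaram and Roberts \cite{CCR}. This explains the existence of the finite map in Section \ref{sec:odd}, which we construct directly.

\subsection{Strategy and organization of the paper}

\paragraph{The main difficulty.} The method of \cite{HS} relies on a parametrization by polynomials without a common zero. The height of a curve is then comparable with the height of its parameters. This remains possible for Theorem \ref{thm:odd}, but it fails for Theorem \ref{thm:main}. The parametrization $f=G^2+\lambda H^3$ vanishes on the locus $G=sL^3$, $H=L^2$, $\lambda=-s^2$, where $L$ is linear. Near this locus, at the real place or at a prime, $f$ can be much smaller than its two summands. So we have to allow large parameters and arbitrary denominators.

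\paragraph{Local volumes.} In Section \ref{sec:param} we recall the parametrization and introduce three covariants. In Section \ref{sec:local} we describe the cancellation at each place and compute the $p$-adic volumes. We measure the total cancellation by a number $Q\ge1$.

\paragraph{Large cancellation.} Section \ref{sec:cusp} gives a power saving for the forms with $Q>X^{1/100}$. Direct counting works until $Q$ is close to $X$. Beyond this point we use an invariant $I$ that vanishes to high order on the locus above. If $I\ne0$, its size and divisibility give $Q\ll X$. If $I=0$, then $H$ satisfies a norm form equation. In the remaining range, $Q$ and $\|H\|$ are both close to $X$, and we use a spacing property of a cubic congruence.

\paragraph{Final sections.} We prove Theorem \ref{thm:main} in Section \ref{sec:proof} and Theorem \ref{thm:odd} in Section \ref{sec:odd}.

\section{Preliminaries}

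Throughout, $\ve>0$ is arbitrarily small and may change from line to line. Implied constants depend at most on $\ve$. Haar measure on $\Q_p$ gives $\Z_p$ volume $1$. For a form $U$ over $\Q_p$, let $|U|_p$ be the largest absolute value of its coefficients. By Gauss's lemma, $|UV|_p=|U|_p|V|_p$. For real forms of bounded degree, $\|UV\|\asymp\|U\|\|V\|$.

We use Davenport's lemma \cite{Dav} in the following standard form.

\begin{lemma}\label{lem:dav}
Let $\mathcal R\subset\R^n$, with $n\le 8$, be a semialgebraic set defined by a bounded number of polynomials of bounded degree. Suppose that $\mathcal R$ lies in a box with sides $A_1,\dots,A_n\ge1$. Then every residue class of $\Z^n$ modulo $q$ has
\[
q^{-n}\vol(\mathcal R)+O\Big(A_1\cdots A_n\sum_iA_i^{-1}\Big)
\]
points in $\mathcal R$.
\end{lemma}

In particular, the error term bounds the number of integer zeros in the box of a non-zero polynomial of bounded degree. We also need a uniform divisor bound.

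\begin{lemma}\label{lem:div}
Let $K$ be a number field of degree at most $6$, let $Z\ge2$, and let $n$ be an integer with $0<|n|\le Z$. There are $O(Z^\ve)$ integers of $K$ that divide $n$ and have all their conjugates bounded by $Z$, uniformly in $K$.
\end{lemma}

\begin{proof}
At most $\tau(n)^6$ ideals divide $(n)$, where $\tau$ is the divisor function. Fix one of them. For the generators in question, the vector of logarithms of the absolute values of the conjugates lies in a cube of side $O(\log Z)$. Cut this cube into cubes of side $1$. Two generators in the same small cube differ by a unit with bounded conjugates, and there are $O(1)$ such algebraic integers of degree at most $6$.
\end{proof}

\section{Sextic forms with a marked 3-torsion point}\label{sec:param}

\subsection{The parametrization}

The following lemma is in \cite{BFT}. We include the short proof.

\begin{lemma}\label{lem:param}
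Let $f$ be a squarefree sextic form over a field $K$ of characteristic $0$. The points of order $3$ in $J_f(K)$ are in bijection with the cubic forms $G$ over $K$ such that $f=G^2+\lambda H^3$ for some $\lambda\in K^*$ and some quadratic form $H$ over $K$. The forms $G$ and $H$ are then coprime.
\end{lemma}

\begin{proof}
Let $\kappa$ be the canonical class of the curve, and let $\pi$ be its map to $\mathbb P^1$. A non-zero $P\in J_f(K)$ equals $[E]-\kappa$ for a unique effective divisor $E$ of degree $2$, which is therefore defined over $K$. The sections of $3\kappa$ are the expressions $\alpha y-G$ with $G$ cubic. So $3P=0$ if and only if $3E=\dv(\alpha y-G)$ for some such section over $K$. If $\alpha=0$, then $E$ is fixed by the hyperelliptic involution, so $P=-P$, which is impossible. Thus we may take $\alpha=1$, and $G$ is unique. Taking the norm gives $\dv(f-G^2)=3\pi_*E$, so $f-G^2=\lambda H^3$.

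Conversely, suppose $f=G^2+\lambda H^3$. A common root of $G$ and $H$ would be a multiple root of $f$. So $y-G$ and $y+G$ have no common zero. Hence $\dv(y-G)=3E$ for an effective divisor $E$ of degree $2$ that is not fixed by the involution, and $[E]-\kappa$ has order $3$.
\end{proof}

\begin{definition}
A \emph{triple} $(G,\lambda,H)$ consists of a cubic form $G$ over $\Q$, a number $\lambda\in\Q^*$ and a primitive integral quadratic form $H$, such that $f=G^2+\lambda H^3$ is integral and squarefree and $\|f\|\le X$.
\end{definition}

Since $H$ is determined up to sign, each point of order $3$ in $J_f(\Q)$ gives exactly two triples.

\subsection{Covariants}

Write $H=h_2x^2+h_1xz+h_0z^2$ and $G=a_3x^3+a_2x^2z+a_1xz^2+a_0z^3$. Define
\begin{gather*}
D=h_1^2-4h_0h_2,\qquad W=H_zG_x-H_xG_z,\qquad I=32S+9\lambda D^2,\\
\text{where}\quad S=h_1(a_1a_2-9a_0a_3)-2h_0(a_2^2-3a_1a_3)-2h_2(a_1^2-3a_0a_2).
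\end{gather*}
Here $S$ is the invariant pairing of $H$ with the Hessian of $G$. So $D$ and $I$ are invariants of $\SL_2$, and the cubic form $W$ is a covariant. (Up to a constant, $I/\lambda$ is the quartic Aronhold invariant of the plane cubic $y^3/\lambda+3Hy+2G$. We will not need this.) We have
\begin{equation}\label{eq:W}
2GW=H_zf_x-H_xf_z.
\end{equation}
If $f$ is squarefree, then $W\ne0$. Indeed, on setting $z=1$ we get $W=2HG'-3H'G$, so $W=0$ would make $f$ a multiple of $H^3$.

We will often change coordinates so that
\begin{equation}\label{eq:normal}
H=u(x^2+ez^2),\qquad G=s(x^3+g_2x^2z+g_1xz^2+g_0z^3),\qquad \lambda u^3=-s^2(1+\theta).
\end{equation}
Then $f/s^2$ is the sum of $-\theta(x^2+ez^2)^3$ and the sextic whose coefficients at $x^6,x^5z,\dots,z^6$ are
\begin{equation}\label{eq:coeffs}
0,\quad 2g_2,\quad g_2^2+2g_1-3e,\quad 2g_0+2g_1g_2,\quad g_1^2+2g_0g_2-3e^2,\quad 2g_0g_1,\quad g_0^2-e^3.
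\end{equation}
Substituting \eqref{eq:normal} into the definitions gives
\begin{equation}\label{eq:I}
D=-4u^2e,\qquad I=-16s^2u\left(4eg_2^2+(2g_1-3e)^2-12g_0g_2+9\theta e^2\right).
\end{equation}

For a cubic form $w=\prod_{i=1}^3(z_ix-x_iz)$ over $\overline\Q$, put $P_i=(x_i,z_i)$ and
\[
\mathcal N_w(H)=\prod_{i<j}\big(H(P_i+P_j)-H(P_i)-H(P_j)\big).
\]
This is an $\SL_2$-invariant of degree $2$ in $w$ and degree $3$ in $H$. If $w$ is squarefree, its three factors are linearly independent linear forms in $H$, as one sees by moving the roots to $0,1,\infty$.

\begin{lemma}\label{lem:I0}
If a triple has $D\ne0$ and $I=0$, then $W$ is squarefree and $32\,\mathcal N_W(H)=-9\lambda D^4$.
\end{lemma}

\begin{proof}
Both claims are unchanged by $\SL_2(\overline\Q)$ and by $(\lambda,H)\mapsto(t^{-3}\lambda,tH)$. So we may assume $H=xz$. Then $D=1$, $S=a_1a_2-9a_0a_3$ and
\[
W=3a_3x^3+a_2x^2z-a_1xz^2-3a_0z^3.
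\]
For $w=\sum w_ix^iz^{3-i}$ we have $\mathcal N_w(xz)=w_0w_3-w_1w_2$. Hence $\mathcal N_W(H)=S$, which gives the formula.

If $x^2$ or $z^2$ divides $W$, then $S=0$ and $I=9\lambda\ne0$. Any other multiple root can be moved to $(1:1)$ by a diagonal substitution, so that $W=(x-z)^2(\alpha x-\beta z)$. Then
\[
(a_3,a_2,a_1,a_0)=(\alpha/3,\,-2\alpha-\beta,\,-\alpha-2\beta,\,\beta/3),
\]
so $S=2(\alpha+\beta)^2$ and $G(1,1)=-\frac83(\alpha+\beta)$. Thus $9f(1,1)=I=0$. By \eqref{eq:W} and Euler's identity, both partial derivatives of $f$ vanish at $(1,1)$. This is impossible, as $f$ is squarefree.
\end{proof}

\section{Local conditions and volumes}\label{sec:local}

\subsection{The $p$-adic places}

In this subsection, congruences are taken in $\Z_p$.

\begin{lemma}\label{lem:padic}
Let $H$ be a primitive quadratic form over $\Z_p$, and let $(G,\lambda)\in\Q_p^5\setminus\Z_p^5$. Then $f=G^2+\lambda H^3$ is integral if and only if the following hold for some $k\ge1$.
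\begin{enumerate}
\item We have $D\equiv0\pmod{8p^k}$. Equivalently, a substitution in $\SL_2(\Z_p)$ takes $H$ to $u(x^2+ez^2)$, with $u\in\Z_p^*$ and $e\equiv0\pmod{2p^k}$.
\item In these coordinates \eqref{eq:normal} holds, with $|s|_p=p^k$ and
\[
\theta\equiv2g_2\equiv2g_0\equiv2g_1-3e\equiv0\pmod{p^{2k}}.
\]
\end{enumerate}
In this case $|G|_p=p^k$ and $|\lambda|_p=p^{2k}$.
\end{lemma}

\begin{proof}
Suppose that $f$ is integral. Then $|G|_p^2=|\lambda|_p=p^{2k}$ for some $k\ge1$. Reducing $p^{2k}f$ modulo $p$ shows that $H$ is a constant times a square modulo $p$. So $h_2$ or $h_0$ is a unit and $h_1\in2\Z_p$, and we can complete the square. The coefficient of $x^6$ in $f$ now gives $|s|_p=p^k$ and $\theta\equiv0\pmod{p^{2k}}$. In particular $g_i\in\Z_p$.

Given these conditions, $f$ is integral exactly when the numbers \eqref{eq:coeffs} vanish modulo $p^{2k}$. Note that $2g\equiv0$ implies $g^2\equiv0$ modulo $p^{2k}$, even for $p=2$. So the vanishing of the first four numbers is equivalent to $2g_2\equiv2g_1-3e\equiv2g_0\equiv0$. These congruences give $e\in2\Z_p$ and $g_1^2\equiv9(e/2)^2$. The fifth condition then reads $3(e/2)^2\equiv0\pmod{p^{2k}}$. Since $p^2\nmid3$, it is equivalent to $e\equiv0\pmod{2p^k}$. The last two conditions follow from the others. This proves both directions.
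\end{proof}

For $k\ge1$, let $m_p(k)$ be the volume of the set of $(G,\lambda,H)\in\Q_p^8$ described in Lemma \ref{lem:padic}. Let $m_p(0)=1-p^{-3}$ be the volume of the set where $H$ is primitive and $(G,\lambda)\in\Z_p^5$.

\begin{proposition}\label{prop:vol}
For $k\ge1$ we have $m_p(k)=|2|_p^{-1}(1-p^{-1})(1-p^{-2})p^{-3k}$. Hence
\[
\sigma_p:=\sum_{k\ge0}m_p(k)=\begin{cases}1-\dfrac{p+2}{p^3(p^2+p+1)}&\text{if }p\ge3,\\[2mm] 55/56&\text{if }p=2.\end{cases}
\]
\end{proposition}

\begin{proof}
Condition (i) says that $h_1\in2\Z_p$ and $(h_1/2)^2\equiv h_0h_2\pmod{2p^k}$. The forms with $h_2$ a unit have volume $(1-p^{-1})|2|_p^2p^{-k}$. For the other forms, $h_0$ is a unit and $p\mid h_1/2$, so their volume is smaller by a factor $p$. The total is $(1-p^{-2})|2|_p^2p^{-k}$.

Fix such an $H$. The variable $s$ ranges over a set of volume $(1-p^{-1})p^k$, and each $g_i$ over a ball of volume $|2|_p^{-1}p^{-2k}$. Given $s$, the variable $\lambda$ ranges over a coset of $\Z_p$. The map $(s,g_2,g_1,g_0)\mapsto G$ is injective, and its Jacobian determinant has absolute value $|s|_p^3=p^{3k}$. By the change of variables formula, the pairs $(G,\lambda)$ have volume $(1-p^{-1})|2|_p^{-3}p^{-2k}$. Multiplying the two volumes gives $m_p(k)$, and summing the geometric series gives $\sigma_p$.
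\end{proof}

\subsection{The real place}

For real $(G,\lambda,H)$, put $r=\max\{1,(|\lambda|\|H\|^3/X)^{1/2}\}$. This is the real analogue of $p^k$.

\begin{lemma}\label{lem:real}
Suppose that $H\ne0$ and $\|G^2+\lambda H^3\|\le X$. Then
\[
\|G\|\ll rX^{1/2},\qquad\|W\|\ll\frac{\|H\|X^{1/2}}r,\qquad|D|\ll\frac{\|H\|^2}r,\qquad|I|\ll\frac{\|H\|X}{r^2}.
\]
For fixed $(\lambda,H)$, all such $G$ lie in two balls of radius $O(X^{1/2}/r)$.
\end{lemma}

\begin{proof}
The first bound is clear, and it implies the other claims when $r$ is bounded. Let $r$ be large. Then $\|G\|\asymp rX^{1/2}$, and \eqref{eq:W} gives the bound for $W$. Two solutions $G,G'$ satisfy $\|G-G'\|\|G+G'\|\ll X$. One of these factors is at least $\|G\|$, so the other is $O(X^{1/2}/r)$.

After a rotation, $H=u(x^2+ez^2)$ with $|e|\le1$ and $|u|\asymp\|H\|$. The coefficient of $x^6$ in $f$ shows that \eqref{eq:normal} holds, with $s^2\asymp r^2X$ and $\theta\ll r^{-2}$. So the $g_i$ are bounded, and the numbers \eqref{eq:coeffs} are $O(r^{-2})$. We deduce in turn that $g_2$, $2g_1-3e$, $g_0$ and $e^2$ are $O(r^{-2})$. Now apply \eqref{eq:I}.
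\end{proof}

\subsection{Consequences for triples}

We attach the following parameters to a triple. Let $\delta=\prod_pp^{k_p}$, where $k_p$ is the integer $k$ of Lemma \ref{lem:padic}, and $k_p=0$ if $(G,\lambda)\in\Z_p^5$. Thus $\delta^2$ is the denominator of $\lambda$. Let $\rho$ and $B$ be the powers of $2$ with $\rho\le r<2\rho$ and $B\le\|H\|<2B$. Put
\[
Q=\delta\rho,\qquad \lambda_1=\delta^2\lambda,\qquad G_1=\delta G.
\]

\begin{proposition}\label{prop:global}
Every triple has the following properties.
\begin{enumerate}
\item $G_1$ is integral, and $\lambda_1$ is a non-zero integer coprime to $\delta$. Moreover $\|G_1\|\ll QX^{1/2}$ and $|\lambda_1|B^3\ll Q^2X$.
\item We have $\delta\mid D$ and $|D|\ll B^2/\rho$.
\item The form $w=2W/\delta$ is integral and $0<\|w\|\ll BX^{1/2}/Q$. In particular, $Q\ll X^{5/2}$ and $B\ll X^2$.
\item If $I\ne0$, then $Q^2\ll BX$.
\item There is a linear form $L$, with integer coefficients in $[0,\delta)$, such that $H_1=-\lambda_1H$ satisfies
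\[
H_1\equiv L^2\pmod\delta,\qquad 3LH_1-L^3\equiv-2\lambda_1G_1\pmod{\delta^2}.
\]
\item The number of triples with the same $(\lambda,H)$ is $O(\delta^\ve(1+X^2/Q^4))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (i) and (ii) follow at once from Lemmas \ref{lem:padic} and \ref{lem:real}.

For (iii), $W$ is integral at the primes not dividing $\delta$. At $p\mid\delta$, equation \eqref{eq:W} gives $|2W|_p\le p^{-k_p}$. The bound for $\|w\|$ comes from Lemma \ref{lem:real}. Since $w\ne0$, we get $Q^3\ll B^3X^{3/2}\ll Q^2X^{5/2}$. This bounds $Q$, and then (i) bounds $B$.

For (iv), equation \eqref{eq:I} and Lemma \ref{lem:padic} show that $I$ is an integer divisible by $\delta^2$. On the other hand $|I|\ll BX/\rho^2$.

For (v), let $p\mid\delta$ and use the coordinates of Lemma \ref{lem:padic}. Put $t=\delta s/u\in\Z_p^*$. Modulo $\delta^2$ we have
\[
H_1\equiv t^2(x^2+ez^2),\qquad-2\lambda_1G_1\equiv t^3(2x^3+3exz^2).
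\]
So $L=tx$ satisfies both congruences in $\Z_p$. Given the first congruence, $3LH_1-L^3$ modulo $\delta^2$ depends only on $L$ modulo $\delta$. We return to the original coordinates and apply the Chinese remainder theorem.

For (vi), let $G,G'$ be two solutions, so that $(G-G')(G+G')$ is integral. At $p\mid\delta$, one factor has norm at least $|2G|_p$, so the other has coefficients in $\frac12\delta\Z_p$. Hence the solutions lie in at most $2^{\omega(\delta)}$ cosets of $\frac12\delta\Z^4$, where $\omega(\delta)$ is the number of prime factors of $\delta$. They also lie in two real balls of radius $O(X^{1/2}/\rho)$.
\end{proof}

\section{Triples with large cancellation}\label{sec:cusp}

By parts (i) and (vi) of Proposition \ref{prop:global}, the number of triples with given $H$, $\delta$ and $\rho$ is
\begin{equation}\label{eq:basic}
\ll\delta^\ve\,\frac{Q^2X}{B^3}\left(1+\frac{X^2}{Q^4}\right).
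\end{equation}
Let $T(\delta,\rho,B)$ be the number of triples with given $\delta$, $\rho$ and $B$. Summing over $H$, we get
\begin{equation}\label{eq:smallQ}
T(\delta,\rho,B)\ll\delta^\ve X^3Q^{-2}\qquad\text{if }Q\le X^{1/2}.
\end{equation}
For larger $Q$ we need the following lemma.

\begin{lemma}\label{lem:spacing}
Let $\delta\ge1$ be an integer and let $Z\ge1$. Call an integer $n\in[0,\delta)$ \emph{admissible} if there are integers $h,g$ with
\[
|h|\le Z\delta,\qquad|g|\le Z\delta^{3/2},\qquad h\equiv n^2\pmod\delta,\qquad g\equiv3nh-n^3\pmod{\delta^2}.
\]
There are $O(Z^3\delta^{15/16})$ admissible integers.
\end{lemma}

\begin{proof}
Put $K=\delta^{1/16}$. There are $O(\delta/K)$ admissible $n$ such that $(n,n+K]$ contains no admissible integer. Suppose now that $n$ and $n+k$ are admissible, where $1\le k\le K$, with corresponding pairs $(h,g)$ and $(h',g')$. Then $h'=h+2nk+k^2-m\delta$ for an integer $m$ with $|m|\ll ZK$. Expanding $3(n+k)h'-(n+k)^3$ gives
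\[
g'-g\equiv3kn^2-3m\delta n+(6nk^2+3kh+2k^3-3m\delta k)\pmod{\delta^2}.
\]
The bracket is $O(ZK^2\delta)$. Hence
\[
|3kn^2-3m\delta n-i\delta^2|\ll Z\delta^{3/2}
\]
for an integer $i$, and necessarily $|i|\ll ZK$. There are $O(Z^2K^3)$ choices of $(k,m,i)$. For each of them, this quadratic inequality has $O(Z^{1/2}\delta^{3/4})$ integer solutions $n$. Since $K^3\delta^{3/4}=\delta^{15/16}$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:cusp}
The number of triples with $Q>X^{1/100}$ is $O(X^{3-1/3000})$.
\end{proposition}

\begin{proof}
Fix $\rho$, $B$ and a dyadic interval for $\delta$, so that $Q$ is fixed up to a factor $2$. By Proposition \ref{prop:global}(iii), there are $O((\log X)^3)$ choices, and all quantities below are at most a fixed power of $X$. Put $\eta=1/2000$. It is enough to show that each choice contributes $O(X^{3-\eta+\ve})$.

By \eqref{eq:smallQ}, the range $Q\le X^{1/2}$ contributes $O(X^{3+\ve}/Q)$, which is acceptable. From now on $Q>X^{1/2}$. Then $(\lambda,H)$ determines $G$ up to $O(X^\ve)$ choices, and \eqref{eq:basic} is $O(X^{1+\ve}Q^2/B^3)$.

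\emph{Step 1: the case $D=0$.} Here $H=\pm L_0^2$ for a primitive linear form $L_0$, so there are $O(B)$ choices for $H$. The form $L_0$ divides $w$, so $B^{1/2}\ll\|w\|\ll BX^{1/2}/Q$. Thus $B\gg Q^2/X$. There are $O(Q)$ choices for $\delta$, so the contribution is
\[
\ll X^{1+\ve}Q^3/B^2\ll X^{3+\ve}/Q\ll X^{5/2+\ve}.
\]

\emph{Step 2: a first bound for $D\ne0$.} We assume $D\ne0$ for the rest of the proof. There are $O(B^3/\rho+B^2)$ forms $H$ with $|D|\ll B^2/\rho$. Indeed, for large $\rho$ one of $|h_0|,|h_2|$ is $\gg B$, and this coefficient and $h_1$ confine the remaining one to an interval of length $O(B/\rho)$. As $\delta\mid D$, each $H$ allows $O(X^\ve)$ values of $\delta$. So the contribution is
\begin{equation}\label{eq:step2}
\ll X^{1+\ve}Q^2(\rho^{-1}+B^{-1}).
\end{equation}
This is acceptable if $Q\le X^{1-\eta}$. We now assume $Q>X^{1-\eta}$.

\emph{Step 3: the case $I=0$.} Put $\delta'=D/\delta$. This is a non-zero integer with $|\delta'|\ll B^2/Q$. By Lemma \ref{lem:I0}, $w$ is squarefree and
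\begin{equation}\label{eq:normform}
8\,\mathcal N_w(H)=-9\lambda_1\delta'^4\ne0.
\end{equation}
Fix $w$, $\lambda_1$ and $\delta'$. Choose root vectors of $w$ whose coordinates are integers of its splitting field, with conjugates bounded by a fixed power of $X$: for a finite root $\alpha$ take $(a\alpha,a)$, where $a$ is the leading coefficient of $w(x,1)$, and for a root at infinity take $(1,0)$. These vectors factor a multiple of $w$ by a non-zero integer of size $X^{O(1)}$. So \eqref{eq:normform} says that three independent linear forms in $H$, with algebraic integer coefficients, have as their product a fixed non-zero integer of size $X^{O(1)}$. By Lemma \ref{lem:div}, there are $O(X^\ve)$ choices for $H$. Each of them determines $\delta=D/\delta'$ and $\lambda$. Counting $w$, $\lambda_1$ and $\delta'$, we find that the contribution is
\[
\ll X^\ve\cdot\frac{B^4X^2}{Q^4}\cdot\frac{Q^2X}{B^3}\cdot\frac{B^2}{Q}=X^{3+\ve}\left(\frac BQ\right)^3.
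\]
This is acceptable if $B\le QX^{-\eta}$.

\emph{Step 4: the remaining range.} If $I\ne0$, then Proposition \ref{prop:global}(iv) gives $B\gg Q^2/X>QX^{-\eta}$. By Step 3, we may therefore assume $B\gg QX^{-\eta}$ in all cases. Then $|\lambda_1|B^3\ll Q^2X$ gives $|\lambda_1|Q\ll X^{1+3\eta}$. Hence
\[
Q\ll X^{1+3\eta},\qquad|\lambda_1|\ll X^{4\eta},\qquad X^{1-2\eta}\ll B\ll X^{1+2\eta},\qquad\|G_1\|\ll X^{3/2+3\eta}.
\]
If $\rho>X^{7\eta}$, then \eqref{eq:step2} is acceptable. Otherwise $\delta\gg X^{1-8\eta}$.

In this last case, take $L$ as in Proposition \ref{prop:global}(v). Evaluating the two congruences at $(x,z)=(1,0)$ shows that $L(1,0)$ is admissible, with $Z\ll X^{19\eta}$. There are $O(X^{1+7\eta})$ choices for $(\delta,\lambda_1)$. By Lemma \ref{lem:spacing}, there are then $O(X^{15/16+60\eta})$ choices for $L(1,0)$. There are $O(X^{1+3\eta})$ choices for $L(0,1)$. As $\lambda_1$ is coprime to $\delta$, these data determine $H$ modulo $\delta$, which leaves $O((1+B/\delta)^3)=O(X^{30\eta})$ choices for $H$. The total is $O(X^{3-1/16+100\eta+\ve})$. This is acceptable, since $101\eta<1/16$.
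\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $m(\delta)=\prod_pm_p(k_p)$ for $\delta=\prod_pp^{k_p}$. By Proposition \ref{prop:vol}, $m(\delta)\le2\delta^{-3}$ and $\sum_\delta m(\delta)=\prod_p\sigma_p$. Consider the real region
\[
\mathcal R(\rho,B)=\{(G,\lambda,H):\ \|G^2+\lambda H^3\|\le X,\ \rho\le r<2\rho,\ B\le\|H\|<2B\}.
\]
Scaling $G$, $\lambda$ and $H$ by $X^{1/2}$, $X/B^3$ and $B$ shows that its volume is $v_\rho X^3$, where $v_\rho$ depends only on $\rho$. Lemma \ref{lem:real} gives $v_\rho\ll\rho^2\cdot\rho^{-4}$. So $\sigma_\infty=\sum_\rho v_\rho$ is finite.

\begin{lemma}\label{lem:main}
If $B^3\le X$, then
\[
T(\delta,\rho,B)=m(\delta)v_\rho X^3+O\left(Q^{22}X^3\left(X^{-1/2}+B^{-1}+B^3/X\right)\right).
\]
\end{lemma}

\begin{proof}
We count integer vectors $(G_1,\lambda_1,H)$. In these coordinates $\mathcal R(\rho,B)$ has volume $\delta^6v_\rho X^3$. It lies in a box with four sides $O(QX^{1/2})$, one side $O(Q^2X/B^3)$ and three sides $O(B)$.

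At the primes dividing $\delta$, we require that $\lambda_1$ is a unit, that $H$ is primitive, and that $G_1^2+\lambda_1H^3\equiv0\pmod{\delta^2}$. These conditions select at most $\delta^{16}$ residue classes modulo $\delta^2$, of total density $\delta^{-6}\prod_{p\mid\delta}m_p(k_p)$.

We impose primitivity at the other primes by M\"obius inversion over the integers $t<2B$ coprime to $\delta$, writing $H=tH'$. For each $t$ and each residue class, Lemma \ref{lem:dav} has error term
\[
O\left(Q^6X^3t^{-3}\left(X^{-1/2}+B^3/X+t/B\right)\right).
\]
Summing over $t$ and over the classes gives the stated error. The main terms add up to $m(\delta)v_\rho X^3+O(X^3/B^2)$. Finally, we remove the zeros of $\lambda_1\operatorname{disc}(G_1^2+\lambda_1H^3)$. This polynomial is non-zero, so its zeros are absorbed in the error term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first count triples. By Proposition \ref{prop:cusp}, we may restrict to $Q=\delta\rho\le X^{1/100}$. Fix such $\delta$ and $\rho$. We apply Lemma \ref{lem:main} to the powers of $2$ in the range $Q^{24}\le B\le X^{1/3}Q^{-8}$. There are $\log X/(3\log2)+O(\log2Q)$ of them. Since $B^3\ll Q^2X$, only $O(\log2Q)$ other values of $B$ occur, and for these we use \eqref{eq:smallQ}. Therefore
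\[
\sum_BT(\delta,\rho,B)=m(\delta)v_\rho\frac{X^3\log X}{3\log2}+O\left(Q^{-2+\ve}X^3+Q^{22}X^{5/2}\log X\right).
\]
Summed over $\delta$ and $\rho$, the error terms give $O(X^3)$. Extending the sum of the main terms to all $\delta$ and $\rho$ also costs $O(X^3)$. So the number of triples is
\begin{equation}\label{eq:triples}
\frac{\sigma_\infty\prod_p\sigma_p}{3\log2}X^3\log X+O(X^3).
\end{equation}

By Lemma \ref{lem:param}, a form with $J_f(\Q)[3]\cong\Z/3\Z$ gives exactly $4$ triples, and every form gives at most $160$. Suppose that $J_f(\Q)[3]$ has order greater than $3$. Then $f$ comes from two triples with $G'\ne\pm G$, and
\[
(G-G')(G+G')=\lambda'H'^3-\lambda H^3\ne0.
\]
By Proposition \ref{prop:cusp}, both triples have $Q\le X^{1/100}$, except for $O(X^{3-1/3000})$ forms. By Proposition \ref{prop:global}(i), there are then $O(X^{1.03+\ve})$ choices for each of $(\lambda,H)$ and $(\lambda',H')$. After clearing denominators, $G$ comes from a factorization of a fixed non-zero integral sextic of size $X^{O(1)}$ into two integral cubics. There are $O(X^\ve)$ such factorizations. So there are $O(X^{3-1/3000})$ forms with $\#J_f(\Q)[3]>3$ in all.

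Thus $N(X)$ is one quarter of \eqref{eq:triples}, up to $O(X^3)$. Proposition \ref{prop:vol} gives the value of $c$.
\end{proof}

\section{Curves with a rational Weierstrass point}\label{sec:odd}

For $v=(a,b,c,d)$, put $E=x^2+bx+d$ and
\[
f_v=x^3E+a^2E^2-6acxE-3c^2x^2+16ac^3.
\]
This is a monic quintic, and expanding shows that
\begin{equation}\label{eq:quintic}
4a^2f_v=(x^3-6acx+2a^2E)^2-(x^2-4ac)^3.
\end{equation}
Let $\Phi(v)=(c_2,c_3,c_4,c_5)$ be the coefficients of the translate of $f_v$ that has no $x^4$ term. If $a,b,c,d$ have weights $1,2,3,4$, then $c_k$ is homogeneous of weight $2k$.

\begin{lemma}\label{lem:quintic}
Let $f=x^5+c_2x^3+\dots+c_5$ be squarefree over a field $K$ of characteristic $0$. The points of order $3$ in $J_f(K)$ are in bijection with the $v\in K^4$ such that $\Phi(v)=(c_2,\dots,c_5)$. Moreover, $\Phi(v)=0$ has only the solution $v=0$ over $\overline\Q$.
\end{lemma}

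\begin{proof}
View $f$ as a sextic form with a root at infinity, and write $f=G^2+\lambda H^3$ as in Lemma \ref{lem:param}. Since $G$ and $H$ are coprime, neither vanishes at infinity. Scale $H$ to be monic, and define $a$ by letting $1/(2a)$ be the leading coefficient of $G$. Then $\lambda=-1/(4a^2)$. After a unique translation, $H=x^2-4ac$ and $2aG=x^3-6acx+2a^2E$ for unique $c$ and $E$ with $\deg E\le2$. The coefficient of $x^5$ shows that $E$ is monic. Conversely, if $f_v$ is squarefree then $a\ne0$, since otherwise $x^2\mid f_v$. So \eqref{eq:quintic} gives the inverse construction.

Suppose that $f_v=t^5$, where $t=x-x_0$. If $a\ne0$, then \eqref{eq:quintic} reads $U^2-V^3=4a^2t^5$, with $U$ and $V$ monic of degrees $3$ and $2$. If $U$ and $V$ were coprime, the Mason--Stothers theorem would give $6\le3+2+1-1$. So they have a common root, which must be $t=0$. Writing $V=t(t+\alpha)$, we see that $U^2=t^3((t+\alpha)^3+4a^2t^2)$ vanishes to order $3$ or $5$, which is impossible. Thus $a=0$. Then $f_v=x^2(x^3+bx^2+dx-3c^2)$, and $v=0$.
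\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
At each place $\nu$ of $\Q$, put
\[
[v]_\nu=\max\{|a|_\nu,|b|_\nu^{1/2},|c|_\nu^{1/3},|d|_\nu^{1/4}\},\qquad[\Phi(v)]_\nu=\max_k|c_k(v)|_\nu^{1/(2k)}.
\]
By Lemma \ref{lem:quintic} and the Nullstellensatz, a power of each of $a,b,c,d$ is a weighted homogeneous combination of the $c_k$. Hence $[v]_\nu\asymp_\nu[\Phi(v)]_\nu$, with equality at all but finitely many places. Define
\[
\Omega_\infty=\{v\in\R^4:[\Phi(v)]_\infty\le1\},\qquad\Omega_p=\{v\in\Q_p^4:p^{-1}<[\Phi(v)]_p\le1\}.
\]
The set $\Omega_\infty$ is a compact semialgebraic neighbourhood of $0$. Each $\Omega_p$ is compact and open, and it is non-empty by scaling. For almost all $p$ it equals $\Z_p^4\setminus(p\Z_p\times p^2\Z_p\times p^3\Z_p\times p^4\Z_p)$, of volume $1-p^{-10}$.

Put $Y=X^{1/40}$. The model $\Phi(v)$ is integral, minimal and of height at most $X$ exactly when $v\in\Omega_p$ for all $p$ and $[\Phi(v)]_\infty\le Y$. Such $v\in\Q^4$ have bounded denominators. By Lemma \ref{lem:dav} and M\"obius inversion, their number is asymptotic to $2c'Y^{10}$, where
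\begin{equation}\label{eq:cprime}
c'=\tfrac12\vol(\Omega_\infty)\prod_p\vol(\Omega_p)>0.
\end{equation}

It remains to show that, for all but $o(Y^{10})$ of these $v$, the polynomial $f_v$ is squarefree and $J_{f_v}(\Q)[3]\cong\Z/3\Z$. The geometric monodromy group on the $3$-torsion of the family of squarefree quintics is $\operatorname{Sp}_4(\F_3)$ \cite{AC}. By Lemma \ref{lem:quintic}, the monodromy group of the family $f_v$ is the stabilizer of a non-zero vector $P$, which fixes only the multiples of $P$. So the cover that parametrizes the other $78$ points of order $3$ has no section, and the exceptional $v$ form a thin set.

By \cite[Theorem 3.6.2]{Serre}, there are a constant $\gamma<1$ and infinitely many primes $p$ such that the $p$-integral points of this thin set occupy at most $\gamma p^4$ classes modulo $p$. Using any $n$ of these primes in Lemma \ref{lem:dav}, we see that the number of exceptional $v$ is $O(\gamma^nY^{10})+O_n(Y^9)$. As $n$ is arbitrary, it is $o(Y^{10})$. Each remaining curve comes from exactly two values of $v$, and $Y^{10}=X^{1/4}$.
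\end{proof}

\end{document}
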